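\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Optimal Universal Steiner Trees for Planar\\ and Apex-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{universal Steiner tree} of a rooted edge-weighted graph is one spanning tree that approximately solves all Steiner tree instances containing the root. For every terminal set, the subtree connecting the terminals should cost little more than an optimal Steiner tree. The worst ratio is called the \emph{stretch}.

For planar graphs, the best achievable stretch was known to lie between $\Omega(\log n)$ and $O(\log^7 n)$. Stretch $O(\log n)$ was known when the tree may use edges of the metric closure. Can a true spanning tree do as well?

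We show that it can: every edge-weighted planar graph has a universal Steiner tree of stretch $O(\log n)$, which is optimal. The same proof gives stretch $O((g+1)\log n)$ for Euler genus $g$, stretch $O(k\log n)$ for treewidth $k$, and stretch $O(\log n)$ for graphs excluding a fixed apex graph as a minor.

The construction is deterministic and uses no partition hierarchy. It grows the tree by shortest-path separators while inflating the lengths of the unused edges. Our main technical contribution is an inflation rule, depending on how the tree has approached each vertex so far, whose losses at all distance scales add up to a constant per round.
\end{abstract}

\section{Introduction}

Many network design problems must be solved before the demands are known. A basic example is the universal Steiner tree problem of Jia, Lin, Noubir, Rajaraman, and Sundaram~\cite{JLNRS05}. We are given a connected graph $G=(V,E,w)$ with $n$ vertices, positive edge lengths, and a root $r$, and we commit to a spanning tree $T$ of $G$. An adversary then reveals a terminal set $S\ni r$, and we pay for the minimal subtree $T\{S\}$ that connects $S$. We call $T$ a \emph{universal Steiner tree (UST) of stretch $\alpha$} if
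\[
w(T\{S\})\le \alpha\cdot\OPT(S)\qquad\text{for every } S\ni r,
\]
where $\OPT(S)$ is the length of a minimum Steiner tree for $S$ in $G$.

A UST yields a deterministic online Steiner tree algorithm, which buys the tree path of each arriving terminal. The online lower bound of Imase and Waxman~\cite{IW91} therefore shows that stretch $\Omega(\log n)$ is necessary. Their instances are the diamond graphs, which are planar and have treewidth $2$.

The problem is much better understood in its \emph{metric} version, where $T$ may join any two vertices by a virtual edge. There, stretch $O(\log^2 n)$ is possible in general~\cite{GHR06}, and stretch $O(\log n)$ is possible for planar metrics~\cite{JLNRS05,BLT14}. These trees do not translate into spanning trees, because the paths that realize the virtual edges cross and form cycles. Busch, Dutta, Radhakrishnan, Rajaraman, and Srinivasagopalan~\cite{BDRRS12} asked whether spanning trees can nevertheless achieve the metric bounds. They obtained stretch $O(\log^{18} n)$ for planar and minor-free graphs. Busch, Chen, Filtser, Hathcock, Hershkowitz, and Rajaraman~\cite{BCFHHR23} later achieved $O(\log^7 n)$ for all graphs, and $O(\log n)$ for bounded doubling dimension or bounded pathwidth. Filtser~\cite{Fil24} pointed out that nothing better than the general bound is known even for planar graphs, and posed improving it for minor-free graphs as an open problem.

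\begin{question}\label{q:main}
Does every planar graph have a universal Steiner tree of stretch $O(\log n)$?
\end{question}

\subsection{Our contributions}

\paragraph{Planar graphs.} We answer Question~\ref{q:main} positively, so the optimal stretch for planar graphs is $\Theta(\log n)$.

\begin{theorem}\label{thm:planar}
Every connected edge-weighted planar graph with $n$ vertices has, for every choice of root, a universal Steiner tree of stretch $O(\log n)$.
\end{theorem}

We use only one consequence of planarity. In a rooted tree, the \emph{root path} of a vertex is its path to the root. Call $G$ \emph{$p$-separable} if the following holds for every rooted spanning tree of $G$ and all vertex weights $\mu\ge0$: there is a union $Z$ of at most $p$ root paths such that every component of $G-Z$ has weight at most $\mu(V)/2$. Planar graphs are $3$-separable~\cite{LT79,Tho04}. Theorem~\ref{thm:planar} is thus the case $p=3$, $U=V$ of the next theorem, in which $U$ is the set of vertices that may become terminals.

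\begin{theorem}\label{thm:general}
Let $G$ be a connected $p$-separable graph with positive edge lengths, and let $r\in U\subseteq V$ with $|U|\ge2$. There is a spanning tree $T$ of $G$ such that
\[
w(T\{S\})\le O(p\log|U|)\cdot\OPT(S)\qquad\text{whenever } r\in S\subseteq U .
\]
The hidden constant is absolute.
\end{theorem}

For fixed $p$, the tree is computed deterministically. The number of operations on reals (including roots and exponentials) is polynomial in $n$ and in the logarithm of the aspect ratio. We make no attempt to optimize constants.

\paragraph{Other graph classes.} An \emph{apex graph} is a graph that becomes planar after one vertex is deleted.

\begin{theorem}\label{thm:classes}
A connected edge-weighted $n$-vertex graph has, for every root, a UST of stretch
\begin{itemize}\itemsep=0pt
\item $O((g+1)\log n)$ if it has Euler genus $g$;
\item $O(k\log n)$ if it has treewidth $k$;
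\item $O_X(\log n)$ if it excludes a fixed apex graph $X$ as a minor.
\end{itemize}
\end{theorem}

The dependence on $n$ is optimal for each of these classes that contains the diamond graphs. The treewidth bound also improves the stretch $O(k^8\log n)$ known for pathwidth $k$~\cite{BCFHHR23}. Our proof does not cover all proper minor-closed classes, since a grid with one universal vertex is not $O(1)$-separable. We leave that case open.

\subsection{Techniques}

The constructions of~\cite{BDRRS12,BCFHHR23} pass through hierarchies of sparse partitions with small strong diameter, and they lose a polynomial in the parameters of the hierarchy. Even trees do not have such partitions with constant parameters~\cite{Fil20}, so we take a different route. The discussion below is informal.

We grow trees $\{r\}=T_0\subseteq T_1\subseteq\dots\subseteq T_L$ in $L=O(\log n)$ rounds. Each round splits every component of $G-T_j$ by $O(1)$ root paths. The boundary of each component stays covered by $O(1)$ root paths, so terminals inside one component have only a few ways to continue once they leave it.

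For a vertex $s$, let $d_j(s)$ be its distance to $T_j$ in $G$. Let $\ell_j(s)$ be its distance to $T_j$ in the final tree, which we call its \emph{escape length}. A charging argument reduces the problem to comparing the two. Roughly, each point of the optimal Steiner tree pays the worst nearby ratio $\ell_j/d_j$ once for each scale of $\ell_j$. We need these payments to total $O(L)$.

\medskip\noindent\textbf{Issue 1 (Drift).} Suppose that each new path runs to the nearest vertex of the current tree. Then a sequence of such paths can lead $s$ steadily away from $T_j$, and $\ell_j(s)/d_j(s)$ can be exponential in the number of rounds. We instead use shortest paths to the root, under lengths that are \emph{inflated} in each round on all edges outside the current tree. Old tree edges become relatively cheap and attract later paths. Uniform inflation by a factor $1+1/L$ gives $\ell_j=O(L\,d_j)$, but this loss may be paid at $L$ different scales.

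\medskip\noindent\textbf{Issue 2 (Locality).} The loss at a scale should depend on how many rounds are spent at that scale. If the distance from $v$ to the tree stays at scale $k$ for $\nu$ rounds, we add $\omega_k\sqrt\nu$ to the inflation factor near $v$. Here $\omega_k$ is a \emph{price} attached to the scale. In isolation, this gives total inflation $\omega_k\sqrt\nu$ and an increment of about $\omega_k/\sqrt\nu$ per round. Their ratio is $\nu$, and the $\nu$ rounds pay for it.

\medskip\noindent\textbf{Issue 3 (Forgetting).} Inflation accumulated at a coarse scale drowns out the increments at finer scales, unless the price rises. But a price that rises between the scales of $\ell_j(s)$ and $d_j(s)$ makes the direct route from $s$ to $T_j$ more expensive, and this loss multiplies the previous one. We raise the price according to the \emph{share} of the total inflation contributed by the scale just completed. With this rule the payments telescope to $O(L)$. Moreover, a long escape forces all intermediate scales to have small shares. The price is therefore constant, up to a bounded factor, on exactly the range of scales where its growth would hurt.

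\subsection{Related work}

Making selected paths cheaper so that later shortest paths follow them is a known device for low-stretch spanning trees; see the petal decomposition of Abraham and Neiman~\cite{AN12}. The tension between attaching to a nearby vertex and keeping root paths short is that of shallow-light trees~\cite{KRY95}. Charging each scale to a local quantity that telescopes over the scales is in the spirit of Fakcharoenphol, Rao, and Talwar~\cite{FRT04}. Recursion on root-path separators with few boundary paths goes back to Thorup~\cite{Tho04}, and path separators were used for USTs in~\cite{BDRRS12}. Section~\ref{sec:sep} adapts arguments of Eppstein~\cite{Epp03} and of Dujmovi\'c, Morin, and Wood~\cite{DMW17}.

\section{Universal Steiner trees from good chains}\label{sec:chain}

This section reduces Theorem~\ref{thm:general} to finding a nested sequence of trees with two properties. Section~\ref{sec:construct} constructs the sequence and proves the first property. Section~\ref{sec:escape} proves the second. Section~\ref{sec:sep} derives Theorem~\ref{thm:classes}.

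\subsection{Chains and scales}

Let $\delta$ be the shortest-path metric of $(G,w)$. We write $x\lesssim y$ if $x\le Cy$ for an absolute constant $C$. Set
\[
B=2^{24},\qquad t_k=B^{3-k}\,w(E)\quad(k\ge0).
\]
A number $x\in(0,w(E)]$ has \emph{scale} $k$ if $t_{k+1}<x\le t_k$, and $0$ has scale $\infty$. Thus all scales are at least $3$, and a larger scale index means a shorter length.

Let $T$ be a spanning tree rooted at $r$. A \emph{chain} in $T$ is a sequence of subtrees $\{r\}=T_0\subseteq\dots\subseteq T_L\subseteq T$ with $L\ge1$. Let $d_j(v)=\delta(v,V(T_j))$, and let $\ell_j(v)\ge d_j(v)$ be the length of the path in $T$ from $v$ to $T_j$. A \emph{region of level $j$} is a component of $G-V(T_j)$.

\begin{definition}\label{def:good}
A chain is \emph{$\beta$-good} if it has the following properties.
\begin{itemize}
\item \textnormal{[Boundary.]} For every $j<L$ and every region $R$ of level $j$, some $\beta$ root paths of $T$ together contain each edge of $T_{j+1}$ that lies on the root path of a vertex of $R$.
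\item \textnormal{[Escape.]} There are numbers $\pi_k(v)\ge0$, with $\sum_{k\ge3}\pi_k(v)\lesssim L$ for every vertex $v$, such that the following holds. If $s\notin T_j$, and $\ell_j(s)$ and $d_j(s)$ have scales $k$ and $m$, then there is an $l\ge m$ with
\[
B^{l-k}\le\pi_k(v)+\pi_l(v)\qquad\text{for all $v$ with }\delta(s,v)\le t_{l+1}/2 .
\]
\end{itemize}
\end{definition}

Theorem~\ref{thm:general} follows at once from the next two lemmas.

\begin{lemma}\label{lem:charge}
If $T$ has a $\beta$-good chain, then $w(T\{S\})\lesssim\beta L\cdot\OPT(S)$ whenever $r\in S\subseteq V(T_L)$.
\end{lemma}

\begin{lemma}\label{lem:exists}
Under the assumptions of Theorem~\ref{thm:general}, some spanning tree has a $6p$-good chain with $U\subseteq V(T_L)$ and $L\le\log_2|U|+1$.
\end{lemma}

\subsection{Proving Lemma~\ref{lem:charge}}

\paragraph{Branches.} We use the long-path decomposition of $T\{S\}$. Assign each edge to a farthest leaf below it, breaking ties by a fixed order of the leaves. The edges assigned to a leaf $s$ form a path $P_s$ going up from $s$. These paths partition the edges of $T\{S\}$, and every leaf is a terminal.

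Let $e_s$ be the first edge of $P_s$ such that the part of $P_s$ from $s$ up to and including $e_s$ has length at least $w(P_s)/2$. We claim that
\begin{equation}\label{eq:double}
w(P_{s'})>2\,w(P_s)\quad\text{if $s\neq s'$ and $e_{s'}$ lies above $e_s$ on a root path.}
\end{equation}
Indeed, let $z$ be the lower end of $e_{s'}$. The path $P_s$ does not contain $e_{s'}$, so it lies between $s$ and $z$. Since $s'$ is a farthest leaf below $z$, the length of $P_s$ is at most the tree distance from $s'$ to $z$. That distance is less than $w(P_{s'})/2$.

Let $j_s<L$ be the index with $e_s\in T_{j_s+1}\setminus T_{j_s}$, and let $k_s$ be the scale of $\ell_{j_s}(s)$. No edge from $s$ up to and including $e_s$ belongs to $T_{j_s}$, so $w(P_s)\le2t_{k_s}$. Let $l_s$ be the index given by the escape property for $(s,j_s)$. Note that $d_{j_s}(s)>t_{l_s+1}$.

\paragraph{Charging.} Let $H$ be an optimal Steiner tree for $S$, with its edges viewed as segments. The path in $H$ from $s$ to $r$ has length at least $d_{j_s}(s)$. Spread the cost $w(P_s)$ uniformly over its initial piece $I_s$ of length $t_{l_s+1}/4$. It suffices to show that every point $x$ of $H$ receives density $\lesssim\beta L$.

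Fix $x$ and a pair $(k,l)$. Consider the leaves $s$ with $x\in I_s$ and $(k_s,l_s)=(k,l)$. Among them, let $s^*$ maximize $j_s$, and put $j=j_{s^*}$. Each of these leaves is within distance $t_{l+1}/2<d_j(s^*)$ of $s^*$, so they all lie in one region of level $j$. Their edges $e_s$ belong to $T_{j+1}$, so by the boundary property these edges lie on $\beta$ root paths. By~\eqref{eq:double}, the leaves whose edge $e_s$ lies on a given root path have total cost at most $4t_k$. Hence the pair $(k,l)$ contributes density at most
\[
\frac{4\beta t_k}{t_{l+1}/4}\lesssim\beta B^{l-k}.
\]

Now let $v$ be a leaf with $x\in I_v$ and $l_v$ as large as possible. Every leaf $s$ with $x\in I_s$ has $\delta(s,v)\le t_{l_s+1}/2$. So every contributing pair satisfies $B^{l-k}\le2\pi_k(v)$ or $B^{l-k}\le2\pi_l(v)$. For fixed $k$, the pairs of the first kind give distinct powers of $B$, which sum to at most $4\pi_k(v)$. For fixed $l$, the pairs of the second kind sum to at most $4\pi_l(v)$. The density at $x$ is therefore $\lesssim\beta\sum_k\pi_k(v)\lesssim\beta L$. \qed

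\section{Constructing the chain}\label{sec:construct}

\subsection{Prices and inflated lengths}

We define the inflation rule for an arbitrary chain, and then check that it can be evaluated while the chain is being built. The \emph{scale of round $i$ at $v$} is the scale of $d_i(v)$. It is nondecreasing in $i$. For $-1\le j\le L$, put
\[
N_k^j(v)=\#\{0\le i\le j: d_i(v)\le t_k\},\qquad
\nu_k^j(v)=N_k^j(v)-N_{k+1}^j(v),\qquad \nu_k(v)=\nu_k^L(v).
\]
So $\nu_k(v)$ counts the rounds of scale exactly $k$ at $v$, and $\sum_k\nu_k(v)\le L+1$.

The \emph{prices} $\omega_k(v)$ are defined by $\omega_0(v)=\omega_1(v)=1$ and, for $k\ge0$, by
\begin{align*}
W_k(v)&=\sum_{l\le k}\omega_l(v)\sqrt{\nu_l(v)},&
\rho_k(v)&=\frac{\omega_k(v)\sqrt{\nu_k(v)}}{W_k(v)},\\
\gamma_k(v)&=\max_{u\in V}\sqrt{\rho_k(u)}\,\Bigl(1-\frac{\delta(u,v)}{t_{k+2}}\Bigr)_{+},&
\omega_{k+2}(v)&=8^{\gamma_k(v)}\,\omega_{k+1}(v).
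\end{align*}
Here $(x)_+=\max(x,0)$, and $\rho_k(v)=0$ if $\nu_k(v)=0$. The number $\rho_k(v)$ is the \emph{share} of scale $k$. Observe that $\sqrt{\rho_k(v)}\le\gamma_k(v)\le1$.

\begin{lemma}\label{lem:prices}
The following hold for all vertices $u,v$ and all $k$.
\begin{enumerate}\itemsep=0pt
\item[(a)] $\omega_k(v)\le\omega_{k+1}(v)\le8\,\omega_k(v)$.
\item[(b)] If $\delta(u,v)\le t_k$, then $\omega_l(u)\le64\,\omega_l(v)$ for all $l\le k$.
\item[(c)] If $\delta(u,v)\le t_{k+1}/2$, then every round of scale $l\le k$ at $u$ has scale $l-1$, $l$, or $l+1$ at $v$. In particular, $W_k(u)\lesssim W_{k+1}(v)$.
\item[(d)] If $d_j(v)\le t_k$, then $\omega_k(v)$ depends only on $T_0,\dots,T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), the function $\gamma_h$ is $(1/t_{h+2})$-Lipschitz. Hence $\log_8\omega_l=\sum_{h\le l-2}\gamma_h$ is $(2/t_l)$-Lipschitz. The first statement of (c) is the triangle inequality, and the second then follows from (a) and (b).

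We prove (d) by induction on $k$; the cases $k\le1$ are trivial. The price $\omega_k(v)$ is determined by $\omega_{k-1}(v)$ and by the shares $\rho_{k-2}(u)$ with $\delta(u,v)<t_k$. Such a vertex $u$ has $d_j(u)\le t_{k-1}$. Thus later rounds do not affect $\nu_l(u)$ for $l\le k-2$. By induction, they affect neither $\omega_l(u)$ for $l\le k-2$ nor $\omega_{k-1}(v)$.
\end{proof}

The \emph{inflation factor} of $v$ in round $j$, truncated at scale $k$, is
\[
A_k^j(v)=\sum_{l<k}\omega_l(v)\sqrt{\nu_l^j(v)}+\omega_k(v)\sqrt{N_k^j(v)} .
\]
It is nondecreasing in $j$, zero for $j=-1$, and positive for $j\ge0$. A nonzero term of index $l$ requires $d_j(v)\le t_l$. So by Lemma~\ref{lem:prices}(d), $A_k^j(v)$ can be computed from $T_0,\dots,T_j$.

For an edge $e=uv$ whose length $w(e)$ has scale $k$, set $w_{-1}(e)=0$ and
\[
\hat w_j(e)=w(e)\cdot\min\{A_k^j(u),A_k^j(v)\},\qquad
w_j(e)=\begin{cases}w_{j-1}(e)&\text{if }e\in T_j,\\ \hat w_j(e)&\text{otherwise.}\end{cases}
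\]
Thus an edge keeps its current length once it joins the tree. The lengths $w_j$ are nondecreasing in $j$, and $w_j\le\hat w_j$.

\subsection{The algorithm}

Each region $R$ carries a set $Q(R)$ of vertices of the current tree. Their root paths will cover the set $\partial R$ of vertices outside $R$ that have a neighbor in $R$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
$\textsc{InflateAndSeparate}(G,r,U)$:\\
Set $T_0=\{r\}$, and $Q(R)=\{r\}$ for each region $R$ of level $0$. For $j=0,1,\dots$:
\begin{enumerate}\itemsep=0pt
\item Compute $w_j$ and a $w_j$-shortest-path tree $\hat T_j\supseteq T_j$ rooted at $r$.
\item If $U\subseteq V(T_j)$, set $L=j$ and return $T=\hat T_j$.
\item For each region $R$ of level $j$, apply $p$-separability to $\hat T_j$ twice. Obtain $Z_1$ for unit weights on $U\cap R$, and $Z_2$ for unit weights on $Q(R)$. Among these at most $2p$ root paths, \emph{select} those that start in $R$.
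\item Let $T_{j+1}$ be the union of $T_j$ and all selected paths. Define $Q(\cdot)$ for the new regions as in the proof of Lemma~\ref{lem:boundary}.
\end{enumerate}
\end{minipage}}
\end{center}

Step 1 is possible. For $j\geq1$, the root paths of $T_j$ are shortest under $w_{j-1}$. They keep their lengths under $w_j$ while no other edge gets shorter, so they remain shortest. We can then extend $T_j$ by giving every other vertex a predecessor on a shortest path. For fixed $p$, the separators in step 3 can be found by trying all $p$-tuples of vertices.

\begin{lemma}\label{lem:boundary}
The algorithm stops with $L\le\log_2|U|+1$, and its chain has the boundary property with $\beta=6p$.
\end{lemma}

\begin{proof}
A root path of $\hat T_j$ stays in one region until it reaches $T_j$, and then stays in $T_j$. So the vertices of a region $R$ that are added in round $j$ are exactly those in $R\cap(Z_1\cup Z_2)$. A new region $R'\subseteq R$ therefore lies in one component of $G-Z_1$, which gives $|U\cap R'|\le|U\cap R|/2$. This bounds $L$.

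We maintain that $|Q(R)|\le4p$ and that the root paths of $Q(R)$ cover $\partial R$. Let $K$ be the component of $G-Z_2$ that contains $R'$. Define $Q(R')$ to consist of $Q(R)\cap K$ together with the lowest vertex in $T_{j+1}$ of each path of $Z_1$ and $Z_2$. Then $|Q(R')|\le2p+2p$.

Let $u\in\partial R'$. If $u\in Z_1\cup Z_2$, then $u$ is covered by $Q(R')$. Otherwise $u\in\partial R$ and $u\in K$, and $u$ lies on the root path of some $q\in Q(R)$. The tree path from $q$ up to $u$ avoids $Z_2$, because $Z_2$ is closed under taking ancestors. Hence $q\in K$, and again $u$ is covered.

Finally, consider the root path in $T$ of a vertex of $R$. It stays in $R$ until it meets a vertex of $\partial R$, and from there on it is covered by the root paths of $Q(R)$. Any earlier edge that belongs to $T_{j+1}$ lies on one of the at most $2p$ paths selected for $R$.
\end{proof}

\section{Proving the escape property}\label{sec:escape}

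Let $\Phi_j(v)$ be the distance from $r$ to $v$ under $w_j$, with $\Phi_{-1}=0$. This \emph{potential} is nondecreasing in $j$, and it stops changing once $v$ joins the tree:
\begin{equation}\label{eq:frozen}
\Phi_j(v)=\Phi_{i-1}(v)\qquad\text{if } v\in T_i\text{ and } j\ge i-1 .
\end{equation}
We first define the quantities that pay for long escapes. We then bound the growth of the potential from above and from below, and compare the two bounds.

\subsection{Credits}

Define
\[
F_k(v)=\frac{W_k(v)}{\omega_k(v)}\ \ge\ \sqrt{\nu_k(v)},\qquad
\kappa_k(v)=\nu_k(v)^{1/4}F_k(v)^{3/2}=\sqrt{\rho_k(v)}\,F_k(v)^2 .
\]
We call $\kappa_k(v)$ the \emph{credit} of $v$ at scale $k$. Note that $\kappa_k(v)\ge\nu_k(v)$.

\begin{lemma}\label{lem:credit}
For all vertices $u,v$:
\begin{enumerate}\itemsep=0pt
\item[(a)] $\sum_k\kappa_k(v)\lesssim L$.
\item[(b)] If $l\le q\le l+O(1)$, then $\nu_l(v)^{1/4}F_q(v)^{3/2}\lesssim\sum_{h=l}^q\kappa_h(v)$.
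\item[(c)] If $l\geq1$ and $\delta(u,v)\le t_{l+1}/2$, then $\kappa_l(u)\lesssim\kappa_{l-1}(v)+\kappa_l(v)+\kappa_{l+1}(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We omit the argument $v$. Let $x_k=W_k/\omega_{k+2}$ and $x_{-1}=0$, so that $F_k/64\le x_k\le F_k$. We claim that
\[
\sqrt{\rho_k}\,x_k^2\le x_{k-1}^2-x_k^2+8\nu_k .
\]
If $\rho_k>1/2$, then $x_k^2\le F_k^2\le4\nu_k$ and the claim follows. If $\rho_k\le1/2$, then $W_k=W_{k-1}/(1-\rho_k)\le4^{\rho_k}W_{k-1}$, while $\omega_{k+2}\ge8^{\sqrt{\rho_k}}\omega_{k+1}$. Hence $x_k\le2^{-\sqrt{\rho_k}}x_{k-1}$, and
\[
x_{k-1}^2-x_k^2\ge(4^{\sqrt{\rho_k}}-1)x_k^2\ge\sqrt{\rho_k}\,x_k^2 .
\]
Summing the claim over $k$ proves (a).

(b) Prices are nondecreasing in the scale, so $F_q\le F_l+\sum_{l<h\le q}\sqrt{\nu_h}$. Now use $\nu_l^{1/4}F_l^{3/2}=\kappa_l$ and $\nu_l^{1/4}\nu_h^{3/4}\le\nu_l+\nu_h\le\kappa_l+\kappa_h$.

(c) Lemma~\ref{lem:prices} gives $F_l(u)\lesssim F_{l+1}(v)$ and $\nu_l(u)\le\nu_{l-1}(v)+\nu_l(v)+\nu_{l+1}(v)$. Apply (b).
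\end{proof}

\subsection{The potential grows slowly near the tree}

Suppose that $v$ is at distance about $t_k$ from $T_i$. A shortest path from $v$ to $T_i$ may pass very close to later paths, where the inflation is much higher than at $v$. The next lemma shows that this does not matter. At such a place, many rounds can be undone at a small cost.

\begin{lemma}\label{lem:growth}
There is an absolute constant $C$ with the following property. If rounds $i\le j$ have the same finite scale $k$ at $v$, then
\[
\Phi_j(v)-\Phi_{i-1}(v)\le C\,t_k\,A_k^j(v).
\]
\end{lemma}

\begin{proof}
We use downward induction on $k$; the statement is vacuous for large $k$. The constants $c_1,c_2$ below do not depend on $C$.

Put $a=A_k^j(v)$ and $M=N_{k-2}^j(v)\ge1$. No round up to $j$ has scale above $k$ at $v$, so $\omega_k(v)\sqrt M\lesssim a$. Consider any vertex $y$ with $\delta(y,v)\le t_k$ and any $J\le j$. Every round counted by $N_{k-1}^J(y)$ is also counted by $M$. By Lemma~\ref{lem:prices}(a--c), the scales $l\le k-2$ contribute $\lesssim a$ to the inflation at $y$. Therefore, for all $q\ge k$,
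\begin{equation}\label{eq:Ay}
A_q^J(y)\lesssim a\Bigl(1+\sum_{l=k-1}^q8^{l-k}\sqrt{N_l^J(y)/M}\Bigr).
\end{equation}
In particular, $A_q^J(y)\le c_1 8^{q-k}a$ for an absolute constant $c_1$. Call the pair $(y,J)$ \emph{crowded} if
\[
N_q^J(y)\ge4c_1B^{-(q-k)/2}M\qquad\text{for some }q>k .
\]

\medskip\noindent\textbf{Uncrowded pairs.} In this case the sum in~\eqref{eq:Ay} is dominated by a geometric series. So $A_q^J(y)\le c_2a$ for all $q\ge k$, where $c_2$ is absolute.

\medskip\noindent\textbf{Crowded pairs.} Let $q$ be a witness and $N=N_q^J(y)\ge1$. The rounds $J-N+1,\dots,J$ have scale at least $q$ at $y$. Group them by scale. By~\eqref{eq:frozen}, rounds of scale $\infty$ do not change the potential of $y$. Applying the induction hypothesis to the other groups gives
\begin{equation}\label{eq:hop}
\Phi_J(y)-\Phi_{J-N}(y)\le\sum_{l\ge q}Ct_l\,c_18^{l-k}a
\le2Cc_1t_ka\,B^{-(q-k)/2}\le\frac{Ct_ka}{2}\cdot\frac NM .
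\end{equation}

\medskip\noindent\textbf{The walk.} Fix a $w$-shortest path from $v$ to $T_i$. It has length at most $t_k$, so its edges have scale at least $k$. Start at $(y,J)=(v,j)$ and track the quantity $f=\Phi_J(y)-\Phi_{i-1}(y)$. As long as $J\ge i$ and $y\notin T_i$, make one of two moves.
\begin{itemize}\itemsep=0pt
\item If $(y,J)$ is crowded, replace $J$ by $J-N$. The drop in $f$ is bounded by~\eqref{eq:hop}.
\item Otherwise, move $y$ along the next edge $e$ of the path. Then $f$ drops by at most $w_J(e)+w_{i-1}(e)\le2c_2a\,w(e)$.
\end{itemize}
When the walk stops, $f\le0$ by monotonicity or by~\eqref{eq:frozen}. Moves of the first kind remove disjoint sets of rounds, all counted by $M$, so their values of $N$ sum to at most $M$. The initial value of $f$ is thus at most $Ct_ka/2+2c_2t_ka$. Taking $C=4c_2$ completes the induction.
\end{proof}

\begin{corollary}\label{cor:upper}
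If $d_i(s)\le t_q$, then
$\displaystyle\Phi_L(s)-\Phi_{i-1}(s)\lesssim\sum_h t_{\max(h,q)}\,\omega_h(s)\sqrt{\nu_h(s)}$.
\end{corollary}

\begin{proof}
Group the rounds $i,\dots,L$ by their scale at $s$. Lemma~\ref{lem:growth} and~\eqref{eq:frozen} bound the left side by $C\sum_{l\ge q}t_lW_l(s)$. Expand $W_l(s)$ and sum over $l$.
\end{proof}

\subsection{A long escape makes the potential grow}

\begin{lemma}\label{lem:lower}
Let $s\notin T_j$, let $k$ be the scale of $\ell_j(s)$, and let $N=N_{k-2}^j(s)$. If $i\le j$ and $d_i(s)\le t_k$, then
\[
\Phi_L(s)-\Phi_{i-1}(s)\gtrsim(j-i+1)\,\frac{t_k\,\omega_k(s)}{\sqrt N}.
\]
\end{lemma}

\begin{proof}
Let $P$ be the path in $T$ from $s$ to its first ancestor $z$ in $T_j$. Since $T$ is a shortest-path tree for $w_L$, we have $\Phi_L(s)=w_L(P)+\Phi_L(z)$. On the other hand, $\Phi_{i-1}(s)\le w_{i-1}(P)+\Phi_L(z)$. No edge of $P$ is in $T_j$, so
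\[
\Phi_L(s)-\Phi_{i-1}(s)\ge w_j(P)-w_{i-1}(P)=\sum_{e\in P}\bigl(\hat w_j(e)-\hat w_{i-1}(e)\bigr).
\]

Let $e\in P$ have scale $q\ge k$, and let $u$ be either end of $e$. Then $\delta(u,s)\le t_k$, so every round $h\in[i,j]$ has scale at least $k-1$ at $u$. Passing from $A_q^{h-1}(u)$ to $A_q^h(u)$ adds one to a single counter under a square root. This counter has index at least $k-1$, and its new value is at most $N_{k-1}^j(u)\le N$. Hence
\[
A_q^h(u)-A_q^{h-1}(u)\ge\frac{\omega_{k-1}(u)}{2\sqrt N}\gtrsim\frac{\omega_k(s)}{\sqrt N}.
\]
The bound holds at both ends of $e$, so it also holds for the minimum that defines $\hat w_h(e)$. Sum over $h$ and $e$, and use $w(P)>t_k/B$.
\end{proof}

\subsection{Paying for an escape}

\begin{lemma}\label{lem:pay}
Let $s\notin T_j$, and let $k\le m$ be the scales of $\ell_j(s)$ and $d_j(s)$. At least one of the following holds:
\begin{enumerate}\itemsep=0pt
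\item[(i)] $B^{l-k}\lesssim\kappa_l(s)$ for some $l\ge m$;
\item[(ii)] $B^{m-k}\lesssim\sum_{l=k-2}^mB^{(k-l)/12}\kappa_l(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the argument $s$ and write
\[
\theta_l=B^{k-l},\qquad N_l=N_l^j,\qquad N=N_{k-2},\qquad \Gamma=F_k+\sqrt N\ge1 .
\]
If $\nu_l\ge1/\theta_l$ for some $l\ge m$, then (i) holds. So assume that $\nu_l<1/\theta_l$ for all $l\ge m$. Since $\nu_m\ge1$, this implies $m>k$. Every round of scale less than $m$ precedes round $j$, so $\nu_h\le N_h$ for $h<m$.

\medskip\noindent\textbf{Step 1: few rounds have intermediate scales.} Let $k\le q\le m$, and let $i=j-N_q+1$ be the first round with $d_i\le t_q$. Combine Lemma~\ref{lem:lower} with Corollary~\ref{cor:upper}, and divide by $t_k\omega_k$. By our assumption, the terms with $h\ge m$ sum to $\lesssim(\omega_m/\omega_k)\theta_m^{1/2}$. We obtain
\begin{equation}\label{eq:master}
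\frac{N_q}{\sqrt N}\lesssim\theta_qF_k+\sum_{k<h<m}\theta_{\max(h,q)}\frac{\omega_h}{\omega_k}\sqrt{\nu_h}+\frac{\omega_m}{\omega_k}\,\theta_m^{1/2}.
\end{equation}
In the middle sum we have $\nu_h\le N$, and in general $\omega_h/\omega_k\le8^{h-k}\le\theta_h^{-1/6}$ for $h\geq k$. So each of the three terms is $\lesssim\Gamma\theta_q^{1/3}$, and
\begin{equation}\label{eq:few}
N_q\lesssim\sqrt N\,\Gamma\,\theta_q^{1/3}\le\Gamma^2\theta_q^{1/3}\qquad(k\le q\le m).
\end{equation}

\medskip\noindent\textbf{Step 2: $\Gamma$ is accounted for near scale $k$.} Put $k'=k+c$, where $c$ is an absolute constant so large that~\eqref{eq:few} gives $N_{k'}\le\sqrt N\,\Gamma/4$ whenever $k'\le m$. If $m<k'$, then $B^{m-k}\lesssim1\le\kappa_m$ and (i) holds. So assume $k'\le m$.

Prices at scales $k-2,\dots,k'$ agree up to a constant factor. Hence $F_k\lesssim F_{k'}$, and $\sqrt{\nu_h}\lesssim F_{k'}$ for $k-2\le h\le k'$. It follows that
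\[
N\le N_{k'}+\sum_{h=k-2}^{k'-1}\nu_h\le\frac N4+O\bigl(\sqrt NF_{k'}+F_{k'}^2\bigr).
\]
Thus $\sqrt N\lesssim F_{k'}$, which gives
\begin{equation}\label{eq:Gamma}
\Gamma\lesssim F_{k'}\qquad\text{and}\qquad\omega_k\Gamma\lesssim W_{k'} .
\end{equation}

\medskip\noindent\textbf{Step 3: the price is flat between scales $k$ and $m$.} Let $k'<l\le m-2$, and let $u$ be a vertex with $\delta(u,s)<t_{l+2}$. Lemma~\ref{lem:prices}, together with~\eqref{eq:few} and~\eqref{eq:Gamma}, gives
\[
\nu_l(u)\le N_{l-1}\lesssim\Gamma^2\theta_l^{1/3},\qquad
\omega_l(u)\lesssim8^{l-k}\omega_k,\qquad
W_l(u)\ge W_{k'+1}(u)\gtrsim W_{k'}\gtrsim\omega_k\Gamma .
\]
For the first inequality, note that the rounds counted by $\nu_l(u)$ have scale between $l-1$ and $l+1<m$ at $s$, so they precede round $j$.

Consequently $\rho_l(u)\lesssim8^{l-k}\theta_l^{1/6}=2^{-(l-k)}$, and so $\gamma_l(s)\lesssim2^{-(l-k)/2}$. The $O(1)$ indices $l$ with $k-1\le l\le k'$ have $\gamma_l(s)\le1$. Therefore $\log_8(\omega_m/\omega_k)=\sum_{l=k-1}^{m-2}\gamma_l(s)=O(1)$, that is,
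\begin{equation}\label{eq:flat}
\omega_m\lesssim\omega_k .
\end{equation}

\medskip\noindent\textbf{Step 4: bounding the ratio.} Return to~\eqref{eq:master} with $q=m$, where $N_m\ge1$. By~\eqref{eq:few} we have $\sum_{k<h<m}\sqrt{\nu_h}\lesssim\Gamma$. With~\eqref{eq:flat}, this yields $1\lesssim\sqrt N\,\Gamma\theta_m+\sqrt{N\theta_m}$. Since $N\le\sqrt N\,\Gamma$, we conclude that
\[
B^{m-k}=1/\theta_m\lesssim\sqrt N\,\Gamma\le\sum_{l=k-2}^m\Gamma\sqrt{\nu_l^j}.
\]

It remains to bound the terms of this sum. For $l<k'$, by~\eqref{eq:Gamma} and Lemma~\ref{lem:credit}(b),
\[
\Gamma\sqrt{\nu_l^j}\lesssim\nu_l^{1/4}F_{k'}^{3/2}\lesssim\sum_{h=l}^{k'}\kappa_h ,
\]
and $\theta_h$ is bounded below by a constant on this range. For $k'\le l\le m$, \eqref{eq:Gamma} and~\eqref{eq:flat} give $\Gamma\lesssim F_l$. Using $\nu_l^j\le\min(\nu_l,N_l)$ and~\eqref{eq:few},
\[
\Gamma\sqrt{\nu_l^j}\le\Gamma\,\nu_l^{1/4}N_l^{1/4}\lesssim\theta_l^{1/12}\nu_l^{1/4}\Gamma^{3/2}\lesssim\theta_l^{1/12}\kappa_l .
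\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
By Lemma~\ref{lem:boundary}, only the escape property remains. For a large absolute constant $C'$, set
\[
\pi_k(v)=C'\sum_{h\ge k-3}B^{(k-h)/12}\kappa_h(v).
\]
Lemma~\ref{lem:credit}(a) gives $\sum_k\pi_k(v)\lesssim L$.

Given $s\notin T_j$, apply Lemma~\ref{lem:pay}. In case (i), use the index $l$ found there. Lemma~\ref{lem:credit}(c) gives $B^{l-k}\le\pi_l(v)$ for all $v$ within distance $t_{l+1}/2$ of $s$. In case (ii), use $l=m$. If $v$ is within distance $t_{m+1}/2$ of $s$, then Lemma~\ref{lem:credit}(c) applies to every term of the sum, and gives $B^{m-k}\le\pi_k(v)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:general}.

\section{Root-path separators for surfaces and apex-minor-free graphs}\label{sec:sep}

For any vertex weights, every tree decomposition has a bag whose removal leaves components of at most half the total weight. Hence a graph of treewidth $k$ is $(k+1)$-separable. For the other classes in Theorem~\ref{thm:classes}, we need bags that are covered by few root paths. The constructions in~\cite{DMW17} are stated for breadth-first trees, so we give proofs for arbitrary trees.

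\begin{lemma}\label{lem:surface}
Let $G$ have Euler genus at most $g$, and let $\mathcal F$ be a spanning forest of $G$ consisting of $c$ rooted trees. Then $G$ has a tree decomposition in which each bag is a union of at most $2g+2c+1$ root paths of $\mathcal F$. In particular, a connected graph of Euler genus $g$ is $(2g+3)$-separable.
\end{lemma}

\begin{proof}
We may assume that $G$ has at least three vertices. After adding edges, possibly loops or parallel edges, we may also assume that $G$ triangulates a surface of Euler genus $g'\le g$. Extend $\mathcal F$ to a spanning tree using $c-1$ edges. Take a spanning tree $D$ of the dual graph that uses only duals of the remaining edges. By Euler's formula, exactly $c-1+g'$ edges are neither in $\mathcal F$ nor dual to an edge of $D$. Let $Y$ be the set of their ends. The bag of a face consists of the root paths of its three corners and of the vertices of $Y$. Every edge of $G$ lies in some bag.

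Fix a vertex $v$, and let $\mathcal F_v$ be the subtree rooted at $v$. If $\mathcal F_v$ meets $Y$, then $v$ is in all bags. Otherwise, $v$ is in the bags of exactly those faces that have a corner in $\mathcal F_v$. Walking once around $\mathcal F_v$ on the surface gives a closed walk in the dual through exactly these faces. Every step uses an edge of $D$, except for at most one step across the edge from $v$ to its parent. So these faces form a subtree of $D$.
\end{proof}

A \emph{vortex of depth $h$} is a graph with distinct \emph{boundary vertices} $v_1,\dots,v_q$ and a path decomposition with bags $X_1,\dots,X_q$ of size at most $h$, where $v_i\in X_i$. We use the following structure theorem. It is the case of an apex graph in the theorem of Dvo\v r\'ak and Thomas, as recorded also in~\cite{DMW17}.

\begin{theorem}[\cite{DT14}]\label{thm:DT}
For every apex graph $X$ there is an $h$ such that every $X$-minor-free graph is a clique-sum of graphs $J$ of the following form. There is a set $A$ of at most $h$ vertices with $J-A=J_0\cup J_1\cup\dots\cup J_m$ and $m\le h$, such that:
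\begin{itemize}\itemsep=0pt
\item $J_0$ is embedded in a surface of Euler genus at most $h$;
\item $J_1,\dots,J_m$ are disjoint vortices of depth $h$, and each meets $J_0$ exactly in its boundary vertices;
\item the boundary vertices of each vortex lie in order on the boundary of a disk, where the disks are disjoint and otherwise avoid $J_0$;
\item every neighbor of a vertex of $A$ lies in $A$ or in a vortex.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:apex}
For every apex graph $X$, connected $X$-minor-free graphs are $O_X(1)$-separable.
\end{lemma}

\begin{proof}
Let $\hat T$ be a spanning tree of $G$ rooted at $r$, and let $\mu$ be vertex weights. The pieces in Theorem~\ref{thm:DT} form a tree decomposition of $G$. So there is a piece $J$ such that every component $K$ of $G-V(J)$ has weight at most $\mu(V)/2$. The neighborhood $\partial K$ of each such component is a clique of $J$.

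Inside the disk of each vortex $J_i$, draw a path through its boundary vertices in order, and a new vertex $z_i$ adjacent to all of them. Call the resulting embedded graph $J_0^+$. We define a rooted spanning forest $\mathcal F$ of $J_0^+$. Each $z_i$ is a root, and it is the parent of the boundary vertices of $J_i$. For any other vertex $v$, the parent is the nearest proper $\hat T$-ancestor of $v$ in $V(J)$. If there is no such ancestor, then $v$ is a root.

This ancestor is adjacent to $v$ in $J$, since the tree path between them is an edge or passes through one component $K$. The edge belongs to $J_0$, since $v$ is in no vortex and has no neighbor in $A$. If $r\in V(J)$, then the only possible root besides the $z_i$ is $r$. Otherwise, those roots lie in $\partial K$ for the component $K$ containing $r$, so they form a clique of $J_0$. In both cases $\mathcal F$ has $O_X(1)$ trees. Apart from a vertex $z_i$, each root path of $\mathcal F$ is contained in a root path of $\hat T$, and it has at most one boundary vertex.

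Apply Lemma~\ref{lem:surface} to $J_0^+$ and $\mathcal F$. In each bag, delete the vertices $z_i$, replace every boundary vertex by its vortex bag, and add $A$. The result is a tree decomposition of $J$, because the boundary vertices whose vortex bags contain a given vertex form a path in $J_0^+$. Each bag is covered by $O_X(1)$ root paths of $\hat T$.

Assign each vertex of $J$ to a bag containing it, and each component $K$ to a bag containing the clique $\partial K$. Choose a weighted centroid of the decomposition tree. After its bag is removed from $G$, each remaining component is either a single $K$, or is assigned entirely to one subtree hanging from the centroid. In both cases it has weight at most $\mu(V)/2$.
\end{proof}

Theorem~\ref{thm:classes} now follows from Theorem~\ref{thm:general} with $U=V$, using the remark on treewidth and Lemmas~\ref{lem:surface} and~\ref{lem:apex}.

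\end{document}
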